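\documentclass[reqno,10pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\om}{\omega}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\YY}{\mathbb{Y}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\nrm}[1]{\lVert #1\rVert}
\newcommand{\trn}[1]{\lVert #1\rVert_{\mathrm{tr}}}
\newcommand{\hsn}[1]{\lVert #1\rVert_{\mathrm{HS}}}
\renewcommand{\Re}{\operatorname{Re}}

\title[Lyapunov exponents and entropy of 2D Euler]
{Upper bounds on the Lyapunov exponents and the entropy of the 2D Euler equations}
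\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the sum of the positive Lyapunov exponents of a solution of the
two-dimensional Euler equations on the torus is at most a constant times the time
average of the $C^{2,\alpha}$ norm of its vorticity. The classical bounds of
Ruelle, Lieb, and Constantin, Foias and Temam diverge as the viscosity vanishes,
and finiteness of this sum appears to have been open even for smooth steady flows.
No H\"older norm of order less than two suffices. We also obtain a bound for the
Navier--Stokes equations that is uniform in the viscosity, and we show that the
Euler flow has finite topological entropy on every compact invariant set of smooth
vorticities.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the rate at which a two-dimensional incompressible flow
separates nearby states when the viscosity is small or absent. On
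$\TT^2=(\mathbb{R}/2\pi\mathbb{Z})^2$, the vorticity of such a flow obeys
\begin{equation}\label{eq:main}
 \partial_t\om+u\cdot\nabla\om=\nu\Delta\om+\nu g,
 \qquad u=-\nabla^\perp(-\Delta)^{-1}\om,
\end{equation}
where $\nabla^\perp=(-\partial_2,\partial_1)$, the function $g$ is smooth and
independent of time, and $\om,g$ have mean zero. For $\nu>0$ these are the
Navier--Stokes equations. Writing the force as $\nu g$ is no restriction, and for
fixed $g$ it makes the Grashof number proportional to $\nu^{-1}$. For $\nu=0$ they
are the Euler equations, and we then set $g=0$.

Let $H$ be the space of real mean-zero functions in $L^2(\TT^2)$, and let
$\cL(t):H\to H$ be the solution operator of \eqref{eq:main} linearized about a
solution $\om$. The sum of the first $N$ Lyapunov exponents is
\[
 \Sigma_N=\limsup_{t\to\infty}\frac1t\log\nrm{\wedge^N\cL(t)},
\]
the largest growth rate of $N$-dimensional volumes. The sum of the positive
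exponents is the supremum of $0$ and the $\Sigma_N$. We write
$\langle F\rangle=\limsup_{t\to\infty}t^{-1}\int_0^tF\,ds$. An exponent
$\alpha\in(0,1)$ is fixed throughout. The constants $C,c>0$, and those implicit in
$\lesssim$, depend on $\alpha$ alone.

For $\nu>0$, the sum of the positive exponents bounds the entropy of the flow
\cite{Th}. D.~Ruelle \cite{Ru} and E.~H.~Lieb \cite{Lieb} estimated it by the energy
dissipation:
\begin{equation}\label{est:RL}
 \Sigma_N\lesssim\nu^{-1}\langle\nrm{\om}_{L^2}^2\rangle .
\end{equation}
P.~Constantin, C.~Foias and R.~Temam \cite{CFT} used the enstrophy balance instead;
see also \cite{DG}. For fixed $g$, and up to logarithms, their argument gives
$O(\nu^{-1/3})$ for the sum and $O(\nu^{-2/3})$ for the dimension of the global
attractor. Numerical work on the growth of the entropy with the Reynolds number
can be found in \cite{CTB}.

These estimates say nothing about an ideal fluid, and smoothness of the flow does
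not by itself repair them. They bound $\Sigma_N$ by the sum of the $N$ largest
eigenvalues of the symmetric part of the linearized operator. When $\nu=0$, that
symmetric part, taken in $H$, is a pseudodifferential operator of order $-2$ in two
dimensions. Its eigenvalues decay like $1/n$, so the method gives only
$\Sigma_N=O(\log N)$, even for analytic flows. This leaves two questions.
\emph{Is the sum of the positive Lyapunov exponents of a smooth ideal flow finite?
Is the entropy of the Euler flow finite on smooth invariant sets?}

To our knowledge the first question has been open even for steady flows. The
unstable eigenvalues have been counted for a single Fourier mode \cite{LLS,DM}, and
index theory bounds their number when the energy--Casimir form has finitely many
negative directions \cite{LZ}. For steady states whose vorticity is a function of
the stream function, Y.~Latushkin and S.~Vasudevan \cite{LV} characterized them as
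the zeros of a Hilbert--Schmidt determinant. Our main result answers the first
question for general, time-dependent flows.

\begin{Thm}\label{thm:euler}
Let $\nu=0$ and let $\om$ be a smooth solution of \eqref{eq:main}. Then
\begin{equation}\label{est:euler}
 \Sigma_N\lesssim\langle\nrm{\om}_{C^{2,\alpha}}\rangle\qquad\text{for all }N.
\end{equation}
If $\om$ is steady, the eigenvalues $\lambda$ of the linearized operator, counted
with algebraic multiplicity, satisfy
\begin{equation}\label{est:LT}
 \sum_{\Re\lambda>0}\Re\lambda\lesssim\nrm{\om}_{C^{2,\alpha}}.
\end{equation}
For every $s<2$, inequality \eqref{est:LT} is false with $C^{s}$ in place of
$C^{2,\alpha}$.
\end{Thm}

Inequality \eqref{est:LT} plays the role of a Lieb--Thirring inequality for the
Euler operator. The bound persists in the presence of viscosity. For $\Omega>0$ put
\begin{equation}\label{def:h}
 \fh=\Omega\log\Big(e+\frac{\nrm{g}_{L^\infty}}{\Omega}\Big).
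\end{equation}

\begin{Thm}\label{thm:NS}
Let $\nu>0$ and let $\om$ be a smooth solution of \eqref{eq:main} with
$\sup_{t\ge0}\nrm{\om(t)}_{C^{2,\alpha}}\le\Omega$. Then
\[
 \Sigma_N\le C\fh-c\nu N^2\qquad\text{for all }N.
\]
\end{Thm}

For example, any smooth steady Euler flow $\om$ solves \eqref{eq:main} for every
$\nu$ if $g=-\Delta\om$. This includes Kolmogorov's laminar flows. By
Theorem~\ref{thm:NS}, the unstable growth rates of such a state have a sum that
stays bounded as $\nu\to0$, and their number is $O(\nu^{-1/2})$.

The proof corrects the trace formula by a total time derivative. We measure volumes
with a weight $M$ built from the operator $A=-i\nabla^\perp\om\cdot\nabla$, which an
ideal flow transports exactly. If $\mathbb{P}_N$ is the projection onto the evolving
volume element, this adds $\frac12\frac{d}{dt}\log\det(\mathbb{P}_NM\mathbb{P}_N)$
to the growth rate. The added term has zero time average, but it cancels the
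divergent part of the trace.

Several of the ingredients have a history. Corrections of the trace by a derivative
go back to G.~A.~Leonov and V.~A.~Boichenko \cite{LB}, and adapted metrics in
Hilbert spaces are studied in \cite{An}. A.~Farhat, A.~Kumar and V.~R.~Martinez
\cite{FKM} differentiated a functional of the moving projection $\mathbb{P}_N$ in
order to detect the Coriolis term in the Navier--Stokes trace. Our weight is a
regularization of $|A|^{-1}$, and so a positive version of the wave action
\cite{BG}. For radial vortices, one angular mode at a time, a related bound on the
growth rate appears in \cite[Lemma~4.10]{Co}. What is new here is the proof that the
corrected symmetric part is of trace class, with no assumption on the level sets of
$\om$, and that the weight is compatible with viscosity.

We turn to the second question. Let $S(t)$ be the solution map of \eqref{eq:main}.
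By a \emph{smooth invariant set} we mean a set $K\subset H$ that is compact in
$C^\infty(\TT^2)$ and satisfies $S(t)K=K$ for all $t\ge0$. We give $K$ the $L^2$
metric and write $h_{\rm top}(K)$ for the topological entropy of $S(1)$ on $K$.

\begin{Thm}\label{thm:entropy}
Let $\nu\ge0$ and let $K$ be a smooth invariant set on which
$\nrm{\om}_{C^{2,\alpha}}\le\Omega$. Then $h_{\rm top}(K)\lesssim\fh$. In particular,
for the Euler equations,
\[
 h_{\rm top}(K)\lesssim\sup_{\om\in K}\nrm{\om}_{C^{2,\alpha}}<\infty .
\]
If $\nu>0$, then also $\dim_HK\le1+C(\fh/\nu)^{1/2}$.
\end{Thm}

For $\nu=0$ this does not follow from Theorem~\ref{thm:euler} and Ruelle's
inequality, which fails when infinitely many directions are neutral. Consider the
weighted shift on $\ell^2(\mathbb{Z})$ that acts on the compact set
$\{|z_j|\le(1+|j|)^{-1}\}$ as the full shift on $[-1,1]^{\mathbb{Z}}$. It is a
compact perturbation of a unitary operator, all its exponents vanish, and its
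entropy is infinite. We therefore need a finite-time volume estimate that is
uniform in $N$, and a counting argument that loses nothing in the neutral
directions.

Three limitations should be kept in mind. The endpoint $s=2$ in
Theorem~\ref{thm:euler} is not decided. We do not address whether the entropy of
the Euler flow can be positive. Finally, no bound on $\Omega$ that is uniform in
$\nu$ is available on the whole global attractor, so Theorem~\ref{thm:entropy}
improves on \cite{CFT} for sufficiently regular invariant sets and not for the
attractor itself.

Section~\ref{sec:prelim} introduces the adapted norm. Section~\ref{sec:volume}
estimates the growth of volumes and proves Theorems~\ref{thm:euler}
and~\ref{thm:NS}. Section~\ref{sec:entropy} proves Theorem~\ref{thm:entropy}. The
Schatten class estimates are proved in Appendix~\ref{app:A}, and the example
showing that two derivatives are needed is in Appendix~\ref{app:B}.

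\section{Mathematical Preliminaries}\label{sec:prelim}

We write $(\cdot,\cdot)$ for the inner product of $H$, and $\nrm{\cdot}$ for its
norm and for operator norms. The trace and Hilbert--Schmidt norms are $\trn{\cdot}$
and $\hsn{\cdot}$. Spectral calculus takes place in the complexification of $H$. Set
\[
 \Lambda=(-\Delta)^{-1},\qquad T=\nabla\Lambda .
\]

\subsection{The linearized equation}
Given a smooth $\om\in H$, let
\[
 v=\nabla^\perp\om,\qquad D=\tfrac12(\nabla v+\nabla v^{\mathsf T}),\qquad
 \fm=\nrm{\om}_{C^{2,\alpha}}.
\]
The H\"older norm is normalized so that $\fm$ bounds $|\om|$, $|v|$, $|\nabla v|$ and
the $\alpha$-H\"older seminorm of $\nabla v$, where matrices carry the operator
norm.

Let $\phi_\tau$ be the flow of $v$. It moves points along the level sets of $\om$
and is not the flow of the fluid. The unitary group $U_\tau\xi=\xi\circ\phi_\tau$
has the skew-adjoint generator
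\[
 X=v\cdot\nabla=iA .
\]
For real $\rho\ne0$ put $\cR_\rho=(\rho+X)^{-1}$, so that
$\cR_\rho^*=-\cR_{-\rho}$. For $\rho>0$ we have
$\cR_\rho=\int_0^\infty e^{-\rho\tau}U_{-\tau}\,d\tau$. Since
$|\nabla\phi_\tau|\le e^{\fm|\tau|}$, it follows that
\begin{equation}\label{est:resH1}
 \nrm{\nabla\cR_\rho\xi},\ \nrm{\nabla\cR_\rho^*\xi}
 \le\frac{\nrm{\nabla\xi}}{\rho-\fm},\qquad\rho>\fm .
\end{equation}
Integration by parts gives
\begin{equation}\label{eq:comm}
 (\Delta X\eta,\zeta)-(X\Delta\eta,\zeta)=-2\int D\nabla\eta\cdot\nabla\zeta\,dx .
\end{equation}
Applying this to $\eta=\Lambda\xi$ and $\zeta=\Lambda\xi'$, we see that
\begin{equation}\label{def:B}
 \BB:=\Lambda X-X\Lambda=-2T^*DT
\end{equation}
is bounded and self-adjoint. In this notation the linearization of \eqref{eq:main}
is
\begin{equation}\label{eq:lin}
 \partial_t\xi+u\cdot\nabla\xi+X\Lambda\xi=\nu\Delta\xi ,
\end{equation}
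where $X$ is formed from $\om(t)$. Its solutions satisfy
\begin{equation}\label{eq:L2}
 \frac{d}{dt}\nrm{\xi}^2+2\nu\nrm{\nabla\xi}^2=(\BB\xi,\xi).
\end{equation}

\subsection{The adapted norm}
For $0<R<R'<\infty$ define
\begin{equation}\label{def:norm}
 \nrm{\xi}_\om^2=\int_R^{R'}\nrm{\cR_\rho\xi}^2\,d\rho+\frac{\nrm{\xi}^2}{R'}
 =(M\xi,\xi),
\end{equation}
where
\[
 M=\mu(A),\qquad \mu(a)=\int_R^{R'}\frac{d\rho}{\rho^2+a^2}+\frac1{R'} .
\]
The function $\mu$ is even, so $M$ is a real operator. Moreover,
\begin{equation}\label{est:mu}
 \frac1{R'}\le\mu(a)\le\frac1R,\qquad
 \mu(a)\ge\int_R^\infty\frac{d\rho}{\rho^2+a^2}\ge\frac1{R+|a|}.
\end{equation}
The cutoff $R'$ makes the norm equivalent to $\nrm{\cdot}$, and it will be sent to
infinity at the end.

\section{Estimation of the Growth of Volume Elements}\label{sec:volume}

Let $\om$ be a smooth solution of \eqref{eq:main}. Throughout this section we assume
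that
\begin{equation}\label{cond:R}
 \nu=0,\qquad\text{or}\qquad
 R\ge10\Big(\sup_{t\ge0}\fm(t)+\nrm{g}_{L^\infty}\Big).
\end{equation}
We first compute the evolution of the integrand in \eqref{def:norm}.

\begin{Lem}\label{lem:evolution}
For every smooth solution $\xi$ of \eqref{eq:lin} and every $\rho\ge R$,
\[
 \frac{d}{dt}\nrm{\cR_\rho\xi}^2+\nu\nrm{\nabla\cR_\rho\xi}^2
 \le(\cR_\rho\BB\cR_\rho\xi,\xi).
\]
\end{Lem}

\begin{proof}
Put $\eta=\cR_\rho\xi$, $\eta^*=\cR_\rho^*\xi$ and $\zeta=\cR_\rho^*\eta$. Then
\[
 X\eta=\xi-\rho\eta,\qquad X\eta^*=\rho\eta^*-\xi,\qquad 2X\zeta=\eta^*-\eta .
\]
Hence
\begin{equation}\label{eq:algebra}
 (\cR_\rho\BB\cR_\rho\xi,\xi)=(\Lambda X\eta,\eta^*)+(\Lambda\eta,X\eta^*)
 =(\Lambda\xi,\eta^*-\eta)=-2(X\Lambda\xi,\zeta).
\end{equation}

Suppose that $\nu=0$. Let $\mathcal U(t)$ be composition with the inverse of the
Lagrangian flow of $u$. This flow preserves area and transports $\om$, so
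$X(t)=\mathcal U(t)X(0)\mathcal U(t)^{-1}$. Therefore
$\nrm{\eta}=\nrm{(\rho+X(0))^{-1}\mathcal U^{-1}\xi}$, while \eqref{eq:lin} reads
$\partial_t(\mathcal U^{-1}\xi)=-\mathcal U^{-1}X\Lambda\xi$. This gives
$\frac{d}{dt}\nrm{\eta}^2=-2(X\Lambda\xi,\zeta)$, as required.

Suppose that $\nu>0$. The derivatives of $\phi_\tau$ in $(t,x)$ of order at most
three are $O(e^{\rho|\tau|/2})$, locally uniformly in $t$. So $\eta$ and $\zeta$ are
$C^3$, which justifies the computation below. Write $D_t=\partial_t+u\cdot\nabla$ and
$F=D_t\om=\nu(\Delta\om+g)$. The Jacobi identity for the Poisson bracket gives
$D_tX\eta=XD_t\eta+\nabla^\perp F\cdot\nabla\eta$. Applying $D_t$ to
$\xi=(\rho+X)\eta$, we obtain
\[
 (\rho+X)D_t\eta=-X\Lambda\xi+\nu\Delta(\rho+X)\eta-\nabla^\perp F\cdot\nabla\eta .
\]
We pair this with $\zeta$, and use $(\rho-X)\zeta=\eta$ and \eqref{eq:comm}:
\[
 \frac12\frac{d}{dt}\nrm{\eta}^2+\nu\nrm{\nabla\eta}^2
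 =-(X\Lambda\xi,\zeta)-2\nu\int D\nabla\eta\cdot\nabla\zeta\,dx
 -\int F\,\nabla^\perp\eta\cdot\nabla\zeta\,dx .
\]
By \eqref{est:resH1} and \eqref{cond:R}, the last two terms are together at most
\[
 \nu\,\frac{4\fm+\nrm{g}_{L^\infty}}{\rho-\fm}\,\nrm{\nabla\eta}^2
 \le\frac\nu2\nrm{\nabla\eta}^2 .
\]
The lemma now follows from \eqref{eq:algebra}.
\end{proof}

Integrating over $\rho\in[R,R']$ and adding $1/R'$ times \eqref{eq:L2}, we get
\begin{equation}\label{est:single}
 \frac{d}{dt}\nrm{\xi}_{\om(t)}^2
 \le-\nu\,\mathcal E(\xi)+(\YY'\xi,\xi)+(\YY\xi,\xi),
\end{equation}
where
\begin{gather*}
 \mathcal E(\xi)=\int_R^{R'}\nrm{\nabla\cR_\rho\xi}^2d\rho
 +\frac{\nrm{\nabla\xi}^2}{R'},\\
 \YY'=\int_{R'}^\infty\big(\rho^{-2}\BB-\cR_\rho\BB\cR_\rho\big)\,d\rho,\qquad
 \YY=\int_R^\infty\cR_\rho\BB\cR_\rho\,d\rho .
\end{gather*}
Let $\xi_1,\dots,\xi_N$ be smooth solutions of \eqref{eq:lin}, and let
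$\Gamma(t)=\det\big[(M\xi_i,\xi_j)\big]$ be their Gram determinant. Fix a time at
which $\Gamma>0$. A constant change of basis makes the solutions orthonormal for
$\nrm{\cdot}_\om$ at that time; call their values there $\varphi_1,\dots,\varphi_N$.
The derivative of $\log\Gamma$ is then the sum of the derivatives of the squared
norms, so \eqref{est:single} gives
\begin{equation}\label{est:trace}
 \frac{d}{dt}\log\Gamma\le-\nu\sum_{j=1}^N\mathcal E(\varphi_j)
 +\sum_{j=1}^N(\YY'\varphi_j,\varphi_j)+\sum_{j=1}^N(\YY\varphi_j,\varphi_j).
\end{equation}
We treat the three sums in turn. Note that the functions $M^{1/2}\varphi_j$ are
orthonormal in $H$.

\subsection{Treating $\sum\mathcal E(\varphi_j)$}
This term is needed only when $\nu>0$. We adapt the argument of Li and Yau \cite{LY}.

\begin{Lem}\label{lem:diss}
$\sum_{j=1}^N\mathcal E(\varphi_j)\ge cN^2$.
\end{Lem}

\begin{proof}
Let $(e_k)_{k\ge1}$ be an orthonormal basis of $H$ consisting of eigenfunctions of
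$-\Delta$, with increasing eigenvalues $\sigma_k\ge ck$. Put
\[
 n_k=\sum_{j=1}^N\Big(\int_R^{R'}(\cR_\rho\varphi_j,e_k)^2\,d\rho
 +\frac{(\varphi_j,e_k)^2}{R'}\Big).
\]
Then $\sum_kn_k=N$ and $\sum_j\mathcal E(\varphi_j)=\sum_k\sigma_kn_k$. By Bessel's
inequality for the family $M^{1/2}\varphi_j$,
\[
 n_k\le\int_R^{R'}\nrm{M^{-1/2}\cR_\rho^*e_k}^2d\rho+\frac{\nrm{M^{-1/2}e_k}^2}{R'}
 =(M^{-1}Me_k,e_k)=1 .
\]
Hence $\sum_k\sigma_kn_k\ge\sigma_1+\dots+\sigma_N\ge cN^2$.
\end{proof}

\subsection{Treating $\sum(\YY'\varphi_j,\varphi_j)$}

\begin{Lem}\label{lem:cutoff}
$\sum_{j=1}^N(\YY'\varphi_j,\varphi_j)\lesssim N\fm\,(\nrm{\om}_{L^\infty}/R')^{1/2}$.
\end{Lem}

\begin{proof}
Since $\nrm{T}\le1$ and $\nrm{\nabla T^*}\le1$, the two expressions in \eqref{def:B}
give
\[
 \nrm{\BB}\le2\nrm{v}_{L^\infty},\qquad\nrm{X\BB}\le2\fm\nrm{v}_{L^\infty}.
\]
Also $\nrm{v}_{L^\infty}^2\lesssim\fm\nrm{\om}_{L^\infty}$ by interpolation. As
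$1-\rho\cR_\rho=\cR_\rho X$ has norm at most one,
\[
 \nrm{(1-\rho\cR_\rho)\BB}\le\min\{\nrm{\BB},\rho^{-1}\nrm{X\BB}\}
 \lesssim\fm\,(\nrm{\om}_{L^\infty}/\rho)^{1/2}.
\]
The same bound holds with $\cR_\rho^*$, and so, by taking adjoints, for
$\BB(1-\rho\cR_\rho)$. It therefore holds for $\BB-\rho^2\cR_\rho\BB\cR_\rho$.
Integration in $\rho$ gives
$\nrm{\YY'}\lesssim\fm\nrm{\om}_{L^\infty}^{1/2}(R')^{-3/2}$. Finally,
$\nrm{\varphi_j}^2\le R'$ by \eqref{est:mu}.
\end{proof}

\subsection{Treating $\sum(\YY\varphi_j,\varphi_j)$}
The following estimate is the heart of the paper. It involves $\om$ at a single
time and is independent of $N$ and $R'$.

\begin{Prop}\label{prop:trace}
For every smooth $\om\in H$ and all $0<R<R'$,
\[
 \trn{M^{-1/2}(\YY+\YY^*)M^{-1/2}}\lesssim\fm\log(e+R/\fm).
\]
\end{Prop}

The case $\om=0$ is trivial. Dividing $\om$, $R$ and $R'$ by $\fm$ divides both sides
by $\fm$, so we may assume that $\fm=1$.

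The proof rests on two facts. The operator $\BB$ becomes trace class when it is
restricted to a bounded part of the spectrum of $A$, and it is then H\"older
continuous under conjugation by $U_\tau$. We prove both in Appendix~\ref{app:A}.

\begin{Lem}\label{lem:green}
Let $\fm=1$, $\Theta\ge10$ and $E=\mathbf 1_{[-\Theta,\Theta]}(A)$. Then
\begin{equation}\label{est:green1}
 \hsn{\,|D|^{1/2}TE}^2+\trn{E\BB E}\lesssim\log\Theta ,
\end{equation}
and, for $0\le\tau\le1/\Theta$,
\begin{equation}\label{est:green2}
 \trn{E(U_\tau\BB U_{-\tau}-\BB)E}\lesssim\Theta^{-\alpha}\log\Theta .
\end{equation}
\end{Lem}

Put $R_1=\max\{R,10\}$ and $\Theta_j=2^{|j|}R_1$. Partition the real line into the
intervals
\[
 I_0=[-R_1,R_1],\qquad I_j=(\Theta_j/2,\Theta_j],\qquad I_{-j}=-I_j\qquad(j\ge1),
\]
and let $E_j=\mathbf 1_{I_j}(A)$. For a pair $(j,l)$ we write $n=\max\{|j|,|l|\}$.

\begin{Lem}\label{lem:offdiag}
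If $|j-l|\ge2$, then $\trn{E_j\BB E_l}\lesssim\Theta_n^{-\alpha}\log\Theta_n$.
\end{Lem}

\begin{proof}
By taking adjoints we may assume that $j>l$. Then $I_j$ lies to the right of $I_l$,
at distance at least $\Theta_n/4$. The operator $A$ is bounded on the ranges of $E_j$
and $E_l$. Every trace class operator $W=E_jWE_l$ therefore satisfies the classical
identity and bound (cf.\ \cite{BDM})
\[
 W=\int_0^\infty e^{-sA}[A,W]e^{sA}\,ds,\qquad
 \trn{W}\le\frac4{\Theta_n}\trn{[A,W]} .
\]
Let $Z_\tau=U_\tau E_j\BB E_lU_{-\tau}$, and take
$W=\Theta_n\int_0^{1/\Theta_n}Z_\tau\,d\tau$. Then
$i[A,W]=\Theta_n(Z_{1/\Theta_n}-Z_0)$, and so
\[
 \trn{Z_0}\le\trn{Z_0-W}+\trn{W}
 \le5\sup_{0\le\tau\le1/\Theta_n}\trn{Z_\tau-Z_0}.
\]
Since $U_\tau$ commutes with $E_j$ and $E_l$, the claim follows from
\eqref{est:green2}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:trace}]
Split $\YY=\YY_0+\YY_1$ according to $\rho\le R_1$ and $\rho\ge R_1$. By
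\eqref{est:mu} and the spectral theorem,
\begin{equation}\label{est:blocks}
 \nrm{M^{-1/2}E_j}^2\le2\Theta_j,\qquad
 \nrm{\cR_\rho E_j}\lesssim\frac1{|\rho|+\Theta_j}
 \quad\text{if }j\ne0\text{ or }|\rho|\ge R_1 .
\end{equation}
Since $\cR_\rho^*=-\cR_{-\rho}$, we have
\[
 \mathbb S:=M^{-1/2}(\YY_1+\YY_1^*)M^{-1/2}
 =\int_{|\rho|\ge R_1}M^{-1/2}\cR_\rho\BB\cR_\rho M^{-1/2}\,d\rho .
\]
The bounds \eqref{est:blocks} and the Cauchy--Schwarz inequality in $\rho$ show that
\[
 \trn{E_j\mathbb SE_l}\lesssim\trn{E_j\BB E_l}\qquad\text{for all }j,l .
\]
We sum the blocks in three groups.

There are at most nine blocks with $n\le1$. By \eqref{est:green1} they contribute
$O(\log R_1)$.

For each $n\ge1$ there are at most $8n$ blocks with $|j-l|\ge2$. By
Lemma~\ref{lem:offdiag} their total contribution is at most
\[
 C\sum_{n\ge1}n\,2^{-\alpha n}(n+\log R_1)\lesssim\log R_1 .
\]

It remains to consider $n\ge2$ and $|j-l|\le1$, where we use a cancellation. In this
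case $I_j$ and $I_l$ lie on the same side of the origin, at a positive distance from
it. The function $\rho\mapsto\cR_\rho E_j\BB E_l\cR_\rho$ thus extends
holomorphically to a neighborhood of the closed upper or the closed lower
half-plane, and it is $O(|\rho|^{-2})$ there. By Cauchy's theorem its integral over
$\mathbb{R}$ vanishes. Consequently
\[
 E_j\mathbb SE_l=-\int_{-R_1}^{R_1}M^{-1/2}\cR_\rho E_j\BB E_l\cR_\rho M^{-1/2}\,d\rho,
\]
and \eqref{est:blocks} and \eqref{est:green1} give
\[
 \trn{E_j\mathbb SE_l}\lesssim\Theta_n\cdot R_1\Theta_n^{-2}\cdot\log\Theta_n
 \lesssim2^{-n}(n+\log R_1).
\]
This is summable, and we conclude that
$\trn{\mathbb S}\lesssim\log R_1\lesssim\log(e+R)$.

The term $\YY_0$ is present only when $R<R_1=10$. Put
\[
 q(a)=\frac1{\mu(a)}\int_R^{R_1}\frac{d\rho}{\rho^2+a^2}.
\]
By \eqref{est:mu}, $q\le1$ everywhere and $q\lesssim2^{-|j|}$ on $I_j$. We factor
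$\BB$ as in \eqref{def:B} and use that $\cR_\rho$ is normal. This gives
\begin{align*}
 \trn{M^{-1/2}\YY_0M^{-1/2}}
 &\le2\int_R^{R_1}\hsn{\,|D|^{1/2}T\cR_\rho M^{-1/2}}^2\,d\rho
 =2\hsn{\,|D|^{1/2}Tq(A)^{1/2}}^2\\
 &\lesssim\sum_j2^{-|j|}\hsn{\,|D|^{1/2}TE_j}^2\lesssim1,
\end{align*}
where the last step uses \eqref{est:green1}.
\end{proof}

\subsection{Assembling the estimates}
The last sum in \eqref{est:trace} is at most half the trace norm in
Proposition~\ref{prop:trace}. We insert this bound and Lemmas~\ref{lem:diss}
and~\ref{lem:cutoff} in \eqref{est:trace}, and integrate in time. Smooth initial
data are dense in $H$, so we obtain the following.

\begin{Prop}\label{prop:volume}
Assume \eqref{cond:R}, and regard $\cL(t)$ as a map from
$(H,\nrm{\cdot}_{\om(0)})$ to $(H,\nrm{\cdot}_{\om(t)})$. Then, for all $N$ and
$t\ge0$,
\[
 \log\nrm{\wedge^N\cL(t)}\le
 C\int_0^t\fm\Big[\log\Big(e+\frac R{\fm}\Big)
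 +N\Big(\frac{\nrm{\om}_{L^\infty}}{R'}\Big)^{1/2}\Big]ds-c\nu N^2t .
\]
With the $L^2$ norm on both spaces, the same holds after adding
$\frac N2\log(R'/R)$ to the right side.
\end{Prop}

\subsection*{Proof of Theorem~\ref{thm:euler}}
We may assume that $\om\ne0$ and that the right side of \eqref{est:euler} is finite.
Take $R=\nrm{\om(0)}_{L^\infty}$. The maximum of $|\om|$ is conserved, so
$R\le\fm(t)$ for all $t$. Proposition~\ref{prop:volume} gives
\[
 \Sigma_N\le C\langle\fm\rangle\big(1+N(R/R')^{1/2}\big).
\]
Letting $R'\to\infty$ proves \eqref{est:euler}.

If $\om$ is steady, the generator $-u\cdot\nabla-X\Lambda$ is a compact perturbation
of a skew-adjoint operator. Its spectrum in $\{\Re\lambda>0\}$ therefore consists of
isolated eigenvalues of finite multiplicity. Take any finite set of them that is
closed under conjugation. The real elements in the sum of their generalized
eigenspaces form an invariant subspace of $H$, of some dimension $N$, on which
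volumes grow exactly like $\exp(t\sum\Re\lambda)$. So $\sum\Re\lambda\le\Sigma_N$,
and \eqref{est:LT} follows. The last assertion of the theorem is proved in
Appendix~\ref{app:B}.\hfill\qed

\subsection*{Proof of Theorem~\ref{thm:NS}}
Take $R=10(\Omega+\nrm{g}_{L^\infty})$. The function $s\mapsto s\log(e+R/s)$ is
increasing, so $\fm\log(e+R/\fm)\lesssim\fh$. Divide the estimate of
Proposition~\ref{prop:volume} by $t$, let $t\to\infty$, and then let
$R'\to\infty$.\hfill\qed

\section{The Entropy and Dimension of Smooth Invariant Sets}\label{sec:entropy}

We now prove Theorem~\ref{thm:entropy}. Fix $R=10(\Omega+\nrm{g}_{L^\infty})$ and a
time $t_0>0$. Let $f=S(t_0)$, and let $L_\om$ be the operator $\cL(t_0)$ along the
orbit of $\om\in K$. Constants denoted by $C_K$ may depend on $K$, $t_0$ and the
equation.

For $\om,\theta\in K$, interpolation and the boundedness of $K$ in $H^6$ give
\begin{equation}\label{est:interp}
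 \nrm{\nabla(\theta-\om)}_{L^\infty}\le C_K\nrm{\theta-\om}^{1/2}.
\end{equation}
The difference $\delta=S(t)\theta-S(t)\om$ solves \eqref{eq:lin} with the source
$\nabla^\perp\Lambda\delta\cdot\nabla\delta$. This source is orthogonal to $\delta$,
and by \eqref{est:interp} its norm is at most $C_K\nrm{\delta}^{3/2}$. Gronwall's
inequality therefore gives $\nrm{L_\om}\le C_K$ and
\begin{equation}\label{est:diff}
 \nrm{f\theta-f\om}\le C_K\nrm{\theta-\om},\qquad
 \nrm{f\theta-f\om-L_\om(\theta-\om)}\le C_K\nrm{\theta-\om}^{3/2}.
\end{equation}

Covering the image of a ball by smaller balls in the usual way would cost a fixed
factor for each neutral direction. We avoid this loss by counting with Gaussian
weights. The computation in the next lemma is the one behind the information
balance of the Kalman filter; see \cite{MN}.

\begin{Lem}\label{lem:gauss}
Let $L:V\to V'$ be a linear map between Euclidean spaces of dimension $d$, and let
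$\cH\ge0$ satisfy $\log\nrm{\wedge^NL}\le\cH$ for $1\le N\le d$. Suppose that
$0<\epsilon\sqrt{2d}\le r/(4d)$. Then there is a random vector $\gamma$ in $V'$ such
that, whenever $|z|\le r$,
\[
 \EE\Big[e^{-|Lz-\gamma|^2/2\epsilon^2}\,
 \mathbf 1_{\{|Lz-\gamma|\le r-r/(4d)\}}\Big]
 \ge\tfrac12e^{-\cH-1}e^{-|z|^2/2\epsilon^2}.
\]
\end{Lem}

\begin{proof}
Define $Q=(1+1/d)\max\{(LL^*)^{1/2},1\}$ on $V'$ by spectral calculus. Then
\[
 Q>1,\qquad\det Q\le e^{\cH+1},\qquad|Q^{-1}Lz|\le\Big(1-\frac1{2d}\Big)|z| .
\]
Let $\gamma$ be centered Gaussian with covariance $\epsilon^2(Q^2-1)$. Completing the
square in an eigenbasis of $Q$ shows that, for every Borel set $O\subset V'$,
\[
 \EE\Big[e^{-|Lz-\gamma|^2/2\epsilon^2}\mathbf 1_{\{Lz-\gamma\in O\}}\Big]
 =\frac{e^{-|Q^{-1}Lz|^2/2\epsilon^2}}{\det Q}\,
 \mathbb{P}\big(Q^{-2}Lz+\gamma'\in O\big),
\]
where $\gamma'$ is centered Gaussian with covariance $\epsilon^2(1-Q^{-2})$. We have
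$|Q^{-2}Lz|\le r-r/(2d)$. By Markov's inequality,
$|\gamma'|\le\epsilon\sqrt{2d}\le r/(4d)$ with probability at least $1/2$. Take $O$
to be the closed ball of radius $r-r/(4d)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:entropy}]
\emph{Step 1: reduction to finitely many modes.} Let $\kappa$ be large, and put
\[
 R'=\kappa^6,\qquad r=\kappa^{-30},\qquad\epsilon=\kappa^{-4}r .
\]
Let $P$ be the projection onto the Fourier modes $0<|k|\le\kappa$. The space $V=PH$
has dimension $d\le9\kappa^2$. For $\kappa$ large enough,
$\epsilon\sqrt{2d}\le r/(4d)$ and $\kappa^{-9}\le1/(4d)$. By \eqref{est:mu} and the
smoothness of $K$, we also have, for $\om\in K$ and $z\in H$,
\begin{equation}\label{est:equiv}
 \kappa^{-3}\nrm{z}\le\nrm{z}_\om\le R^{-1/2}\nrm{z},\qquad
 \nrm{(1-P)\om}\le\kappa^{-40}.
\end{equation}
The resolvent identity, \eqref{est:resH1} and \eqref{est:interp} show that the
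resolvents formed from $\om$ and $\theta$, applied to $z\in V$, differ by at most
$C_K\rho^{-2}\kappa\nrm{\theta-\om}^{1/2}\nrm{z}$ for $\rho\ge R$. By
\eqref{def:norm} and the triangle inequality,
\begin{equation}\label{est:base}
 \big|\nrm{z}_\theta-\nrm{z}_\om\big|
 \le C_K\kappa\nrm{\theta-\om}^{1/2}\nrm{z},\qquad z\in V .
\end{equation}

Let $\Pi$ be the projection onto $V$ that is orthogonal for $\nrm{\cdot}_{f\om}$, and
define
\[
 \widetilde L_\om=\Pi L_\om|_V:(V,\nrm{\cdot}_\om)\to(V,\nrm{\cdot}_{f\om}).
\]
Since $\Pi$ is a contraction and $d/\sqrt{R'}\le9/\kappa$,
Proposition~\ref{prop:volume} gives, for large $\kappa$,
\[
 \log\nrm{\wedge^N\widetilde L_\om}\le\cH:=C\fh t_0+1\qquad(1\le N\le d).
\]
Moreover $\Pi P=P$. So if $\nrm{\theta-\om}\le3\kappa^3r$, then \eqref{est:diff} and
\eqref{est:equiv} yield
\begin{equation}\label{est:error}
 \nrm{P(f\theta-f\om)-\widetilde L_\om P(\theta-\om)}_{f\om}
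 \le C_K\big((\kappa^3r)^{3/2}+\kappa^{-40}\big)\le\tfrac12\kappa^{-9}r .
\end{equation}

\emph{Step 2: an induction.} Let $\sigma>0$, and enlarge $\kappa$ so that
$3\kappa^3r\le\sigma$. Let $\cS\subset K$ be a nonempty finite
$(n,\sigma)$-separated set. This means that any two distinct points
$\theta,\theta'\in\cS$ satisfy $\nrm{f^i\theta-f^i\theta'}>\sigma$ for some
$0\le i\le n$.

We construct nonempty sets $\cS\supset\cS_0\supset\dots\supset\cS_n$, base points
$\om_i\in f^i\cS_i$ and centers $p_i\in V$ such that
\begin{equation}\label{eq:tube}
 z_i(\theta):=Pf^i\theta-p_i\quad\text{satisfies}\quad
 \nrm{z_i(\theta)}_{\om_i}\le r\qquad(\theta\in\cS_i).
\end{equation}
By \eqref{est:equiv}, this forces $f^i\cS_i$ to have diameter at most $3\kappa^3r$.
We keep track of the weighted count
\[
 Z_i=\sum_{\theta\in\cS_i}\exp\big(-\nrm{z_i(\theta)}_{\om_i}^2/2\epsilon^2\big).
\]

To begin, cover $K$ by $n_0$ sets of diameter at most $R^{1/2}\epsilon$; the number
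$n_0$ does not depend on $n$ or $\cS$. Let $\cS_0$ be the largest intersection of
$\cS$ with one of these sets, choose $\om_0\in\cS_0$, and put $p_0=P\om_0$. Then
\eqref{eq:tube} holds and $Z_0\ge\#\cS/(2n_0)$.

Suppose that stage $i$ is complete, and write $\widetilde L=\widetilde L_{\om_i}$.
Apply Lemma~\ref{lem:gauss} to each $z_i(\theta)$ and sum over $\theta\in\cS_i$. Some
realization of $\gamma$ does at least as well as the expectation. For that
realization, set
\[
 y(\theta)=\widetilde Lz_i(\theta)-\gamma,\qquad
 \cS_{i+1}=\{\theta\in\cS_i:\nrm{y(\theta)}_{f\om_i}\le r-r/(4d)\}.
\]
Then
\[
 \sum_{\theta\in\cS_{i+1}}\exp\big(-\nrm{y(\theta)}_{f\om_i}^2/2\epsilon^2\big)
 \ge\tfrac12e^{-\cH-1}Z_i>0 .
\]
Choose any $\om_{i+1}\in f^{i+1}\cS_{i+1}$, and put
$p_{i+1}=Pf\om_i+\widetilde L(p_i-P\om_i)+\gamma$. For $\theta\in\cS_{i+1}$,
\[
 z_{i+1}(\theta)-y(\theta)
 =P(f^{i+1}\theta-f\om_i)-\widetilde LP(f^i\theta-\om_i),
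\]
and this is bounded by \eqref{est:error}. In particular
$\nrm{z_{i+1}(\theta)}\le\kappa^3r$. We also have
$\nrm{\om_{i+1}-f\om_i}\le C_K\kappa^3r$ by \eqref{est:diff}. So, by
\eqref{est:base}, moving the base point from $f\om_i$ to $\om_{i+1}$ changes the norm
of $z_{i+1}(\theta)$ by at most $C_K\kappa^{11/2}r^{3/2}\le\frac12\kappa^{-9}r$.
Altogether,
\[
 \nrm{z_{i+1}(\theta)}_{\om_{i+1}}\le\nrm{y(\theta)}_{f\om_i}+\kappa^{-9}r\le r .
\]
Thus \eqref{eq:tube} holds at stage $i+1$. Since $\kappa^{-9}r^2/\epsilon^2\le1$, we
also get
\[
 Z_{i+1}\ge e^{-\cH-3}Z_i .
\]

\emph{Step 3: the entropy.} Any two points of $\cS_n$ stay within distance
$3\kappa^3r\le\sigma$ of each other at the times $0,\dots,n$. Hence $\cS_n$ is a
single point, and $Z_n\le1$. It follows that
\[
 \#\cS\le2n_0\,e^{n(\cH+3)} .
\]
As $\sigma$ was arbitrary, the entropy of $f$ on $K$ is at most $C\fh t_0+4$. This
entropy equals $t_0\,h_{\rm top}(K)$. Letting $t_0\to\infty$ gives
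$h_{\rm top}(K)\lesssim\fh$.

\emph{Step 4: the dimension.} Let $\nu>0$. We use the theorem of Douady--Oesterl\'e
and Constantin--Foias--Temam \cite[Chapter~V, Theorem~3.1]{Te}. It applies to a
compact subset $K$ of a Hilbert space and a map with $fK=K$ that is uniformly
differentiable on $K$, with uniformly bounded derivatives $L_\om$. It states that
$\dim_HK\le N$ whenever $\sup_{\om\in K}\nrm{\wedge^NL_\om}<1$.

The differentiability holds by \eqref{est:diff}. Let $N$ be the least positive
integer with $c\nu N^2>C\fh$, for the constants of Theorem~\ref{thm:NS}. The bound in
Proposition~\ref{prop:volume} is uniform on $K$. It gives
$\sup_K\nrm{\wedge^NL_\om}<1$ once $R'$ and then $t_0$ are large enough. Hence
$\dim_HK\le N\le1+C(\fh/\nu)^{1/2}$.
\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:green}}\label{app:A}

Recall that $\fm=1$ and $\Theta\ge10$. We write $|x-y|$ for the distance on the torus
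and use the convention $0\cdot\infty=0$. Lift the flow to $\mathbb{R}^2$, choosing
lifts of $x$ and $y$ that realize their distance. For $|\tau|\le1/\Theta$,
Gronwall's inequality gives
\begin{equation}\label{est:flow}
 |\phi_\tau x-\phi_\tau y-(x-y)|\le2|\tau||x-y|,\qquad
 |v(\phi_\tau x)-v(x)|\le\tfrac12|v(x)| .
\end{equation}
Points move a distance at most $1/10$ in time $1/\Theta$. Therefore, on the torus,
\begin{equation}\label{est:speed}
 \tfrac12|\tau-\tau'||v(x)|\le|\phi_\tau x-\phi_{\tau'}x|\le2|\tau-\tau'||v(x)|,
 \qquad\tau,\tau'\in[0,1/\Theta].
\end{equation}

The first lemma says that averaging along the level sets of $\om$ brings a kernel of
size $1/|x-y|$ into $L^2$.

\begin{Lem}\label{lem:HS}
Let $w\ge0$ be bounded and measurable, and let $\mathcal K$ be an integral operator
whose kernel satisfies $|k(x,y)|\le1/|x-y|$. Then
\[
 \hsn{w^{1/2}\mathcal KE}^2\lesssim\int w(x)\log\Big(e+\frac\Theta{|v(x)|}\Big)dx .
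\]
\end{Lem}

\begin{proof}
Let $\overline U=\Theta\int_0^{1/\Theta}U_\tau\,d\tau$. Then
$\overline U=\beta(A/\Theta)$ with $\beta(a)=(e^{ia}-1)/(ia)$, and $|\beta|\ge1/2$ on
$[-1,1]$. So $E$ is the product of $\overline U$ and an operator of norm at most $2$,
and it suffices to estimate $\hsn{w^{1/2}\mathcal K\overline U}$.

The kernel of $\mathcal K\overline U$ is
$\Theta\int_0^{1/\Theta}k(x,\phi_{-\tau}y)\,d\tau$, and
$|k(x,\phi_{-\tau}y)|\le2/|\phi_\tau x-y|$ by \eqref{est:flow}. Recall that
\[
 \int_{\TT^2}\frac{dy}{|y-x_1||y-x_2|}\lesssim\log\Big(e+\frac1{|x_1-x_2|}\Big).
\]
By \eqref{est:speed}, the squared $L^2_y$ norm of the kernel is therefore at most
\[
 C\Theta^2\int_0^{1/\Theta}\!\!\int_0^{1/\Theta}
 \log\Big(e+\frac2{|\tau-\tau'||v(x)|}\Big)d\tau\,d\tau'
 \lesssim\log\Big(e+\frac\Theta{|v(x)|}\Big).
\]
Multiply by $w(x)$ and integrate in $x$.
\end{proof}

The second lemma handles the critical points of $\om$, which may be arbitrarily
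degenerate.

\begin{Lem}\label{lem:critical}
$\int|\nabla v|\log(e+1/|v|)\,dx\lesssim1$.
\end{Lem}

\begin{proof}
Let $b$ be a component of $v$ restricted to a coordinate circle. For $0<\delta\le1$,
divide the circle into $O(1/\ell)$ arcs of length at most
$\ell=\delta^{1/(1+\alpha)}$. On an arc where $b'$ has a zero, $|b'|\le\ell^\alpha$.
On any other arc $b$ is monotone, so the integral of $|b'|$ over the part where
$|b|\le\delta$ is at most $2\delta$. Hence
\[
 \int_{\{|b|\le\delta\}}|b'|\lesssim\ell^\alpha+\delta/\ell
 \lesssim\delta^{\alpha/(1+\alpha)} .
\]
Summing over $\delta=2^{-j}$, $j\ge0$, gives $\int|b'|\log(e+1/|b|)\lesssim1$. Now
use $|v|\ge|b|$, integrate in the other variable, and sum over the components and
the directions.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:green}]
The kernel of $T$ is $\nabla G(x-y)$, where the Green function $G$ of the torus
satisfies $|\nabla G(x)|\lesssim|x|^{-1}$ and $|\nabla^2G(x)|\lesssim|x|^{-2}$. By
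Lemma~\ref{lem:critical},
\begin{equation}\label{est:weight}
 \int|D|\log(e+\Theta/|v|)\,dx\lesssim\log\Theta .
\end{equation}
Lemma~\ref{lem:HS} then gives $\hsn{\,|D|^{1/2}TE}^2\lesssim\log\Theta$. By
\eqref{def:B}, $\trn{E\BB E}\le2\hsn{\,|D|^{1/2}TE}^2$. This proves
\eqref{est:green1}.

Next let $T_\tau=U_\tau TU_{-\tau}$ and $D_\tau=D\circ\phi_\tau$, where $U_\tau$ acts
on each component. Then $U_\tau\BB U_{-\tau}=-2T_\tau^*D_\tau T_\tau$, and so
\[
 U_\tau\BB U_{-\tau}-\BB
 =-2\big[T_\tau^*(D_\tau-D)T_\tau+(T_\tau-T)^*DT_\tau+T^*D(T_\tau-T)\big].
\]
The kernel of $T_\tau$ is $\nabla G(\phi_\tau x-\phi_\tau y)$. By \eqref{est:flow} it
is $O(1/|x-y|)$, and by the mean value theorem the kernel of $T_\tau-T$ is
$O(\tau/|x-y|)$. By \eqref{est:speed}, $|D_\tau-D|\lesssim\tau^\alpha|v|^\alpha$.

After multiplication by $E$ on both sides, each of the three terms is a product of
two Hilbert--Schmidt operators covered by Lemma~\ref{lem:HS}, with a bounded matrix
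between them. We take $w=|D_\tau-D|$ for the first term and $w=|D|$ for the other
two. Using \eqref{est:weight}, we obtain
\[
 \trn{E(U_\tau\BB U_{-\tau}-\BB)E}
 \lesssim\int\big(\tau^\alpha|v|^\alpha+\tau|D|\big)
 \log\Big(e+\frac\Theta{|v|}\Big)dx
 \lesssim\tau^\alpha\log\Theta .
\]
This proves \eqref{est:green2}.
\end{proof}

\section{Proof that \eqref{est:LT} fails below two derivatives}\label{app:B}

We use the Kolmogorov flow $\om=\cos nx_2$, for which $\nrm{\om}_{C^s}=O(n^s)$. Its
instability is classical \cite{MS,Liu}. We include a short proof that
\begin{equation}\label{est:lower}
 \sum_{\Re\lambda>0}\Re\lambda\ge cn^2\qquad\text{for large }n,
\end{equation}
which rules out \eqref{est:LT} with the $C^s$ norm for any $s<2$.

The linearized operator is $n^{-1}\sin(nx_2)\,\partial_1(1-n^2\Lambda)$. Let $k_1,k_2$
be integers such that $p=k_1/n\in[\frac12,\frac35]$ and
$q=k_2/n\in[-\frac1{10},\frac1{10}]$. The closed span of the modes
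$e_j=(2\pi)^{-1}e^{i(k_1x_1+(k_2+jn)x_2)}$, $j\in\mathbb{Z}$, is invariant. On it the
operator equals $JB$, where
\[
 Je_j=\frac p2(e_{j+1}-e_{j-1}),\qquad Be_j=\beta_je_j,\qquad
 \beta_j=1-\frac1{p^2+(q+j)^2}.
\]
Here $J^*=-J$, $\beta_0\le-1.7$, and $\frac1{20}\le\beta_j\le1$ for $j\ne0$.

On the span of the $e_j$ with $j$ even, $W=J^*BJ$ is nonnegative and $(JB)^2=-WB$.
On this subspace the self-adjoint operator $W^{1/2}BW^{1/2}$ is a rank-one
perturbation of a nonnegative operator, so any negative point of its spectrum is an
eigenvalue. With $b=\beta_1+\beta_{-1}\ge\frac1{10}$, we have
\[
 We_0=\frac{p^2}4\big(be_0-\beta_1e_2-\beta_{-1}e_{-2}\big).
\]
The Rayleigh quotient of $W^{1/2}BW^{1/2}$ at $W^{1/2}e_0$ is therefore
\[
 \frac{(BWe_0,We_0)}{(We_0,e_0)}\le\frac{p^2}4(\beta_0+1)\,b\le-\frac1{256}.
\]
Hence $W^{1/2}BW^{1/2}y=-\lambda^2y$ for some $y\ne0$ and $\lambda\ge\frac1{16}$. The
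vector $z=W^{1/2}y$ is nonzero and satisfies $(JB)^2z=\lambda^2z$. Since $JBz$
involves only odd indices, $z+\lambda^{-1}JBz$ is nonzero, and it is an eigenvector of
$JB$ with eigenvalue $\lambda$.

For large $n$ there are at least $cn^2$ admissible pairs $(k_1,k_2)$, and their
invariant subspaces are mutually orthogonal. This proves \eqref{est:lower}.\hfill\qed

\end{document}
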